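\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\clue}{\mathsf{clue}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sG}{\mathsf{G}}
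\newcommand{\rr}{\mathbf{r}}
\newcommand{\RSW}{\mathrm{RSW}}
\newcommand{\Hyp}{\mathrm{Hyp}}

\begin{document}

\title{From sparse reconstruction to noise sensitivity:\\
critical FK percolation with cluster weight close to one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that crossing events of the critical FK random cluster model on $\Z^2$ are noise sensitive under the heat-bath dynamics, for every cluster weight $q$ in a fixed interval $[1,q_0]$ with $q_0>1$. The crossing of a box of size $n$ is forgotten in time $n^{-c}$, during which only a vanishing fraction of the edges is updated. We also prove a static counterpart: a random set that contains all but an $n^{-c}$ fraction of the edges has vanishing clue about the crossing.

Both results come from a theorem on sparse reconstruction. If each cluster is marked with probability $1-1/q$, then the small marked clusters say asymptotically nothing about macroscopic crossings. Given these clusters, however, the model is close enough to a product measure for Fourier analysis to apply. The reconstruction theorem is a non-asymptotic form of the Harris criterion, proved by an induction on scales.
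\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Background and motivation}

Benjamini, Kalai and Schramm \cite{BKS} discovered that crossing events of critical planar percolation are \emph{noise sensitive}: resampling a small fraction of the edges makes them asymptotically independent of their former values. Schramm and Steif \cite{SS} showed that a polynomially small fraction is enough, and Garban, Pete and Schramm \cite{GPS} found the exact threshold. See \cite{GS} for an overview and \cite{TV1} for a non-spectral approach.

The natural next case is the critical FK random cluster model with cluster weight $q>1$. Here the role of dynamical percolation is played by the heat-bath dynamics; see \cite{DGP}. Simulations \cite{DGS} show that some global observables begin to decorrelate after much less than one update per edge. A proof of complete decorrelation meets several obstacles at once. There is no Fourier basis, correlations decay only polynomially, and the update of an edge depends on connections at all distances.

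Galicza and Pete \cite{GP1,GP2} approached noise sensitivity for dependent measures through an easier problem. The \emph{clue} of a set $U$ of coordinates about a function $f$ is
$$
\clue(f\,|\,U):=\frac{\Var\big(\E[f\,|\,\omega_U]\big)}{\Var(f)}\,,
$$
and \emph{sparse reconstruction} means that a set of vanishing density has non-vanishing clue. In \cite{GP2} they exclude this for high temperature Ising models. They present such results as a weak form of noise sensitivity, for which no method was then available beyond independent inputs. Since then, Tassion and Vanneuville \cite{TV2} have proved that spin crossings in the high temperature Ising model on the triangular lattice are noise sensitive. That measure mixes exponentially and its dynamics is local. They point out that spin crossings stop being sensitive at the critical temperature.

In this paper we prove noise sensitivity for the critical FK model, for an interval of values of $q$. To our knowledge it was not known for any $q>1$. We also show that the relation between the two problems can be reversed: our theorem is \emph{deduced} from the absence of sparse reconstruction, for a sample that consists of clusters instead of edges.

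\subsection{Noise sensitivity and small clue results}

The model is defined in Subsection~\ref{ss.FK}. In the first three theorems, $n\ge2$, $L\ge 4n$, and $\mu$ is the critical FK measure with cluster weight $q$ on any finite subgraph of $\Z^2$ containing the box $[-L,L]^2$, with any boundary condition. In the \emph{heat-bath dynamics} $(\omega_t)_{t\ge0}$, started from $\mu$, each edge is resampled at rate one from its conditional law given the others. Let $f_n$ be the indicator of an open left-right crossing of $[-n,n]^2$.

The constants $q_0>1$ and $c>0$ below are absolute, and we write
$$
\eta_{n,L}:=(\log n)^{-c}+(n/L)^{c}.
$$

\begin{thm}[Noise sensitivity of critical FK percolation]\label{t.NS}
There exist $q_0>1$ and $c,C>0$ such that, for all $q\in[1,q_0]$ and $t>0$,
$$
\Cov\big(f_n(\omega_0),f_n(\omega_t)\big)\le C\big(\eta_{n,L}+n^{-c}\,t^{-1/2}\big).
$$
In particular, if $n\to\infty$, $L/n\to\infty$ and $t_n\ge n^{-c}$, then the crossing events at times $0$ and $t_n$ are asymptotically independent.
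\end{thm}

Note that $q$ stays fixed as $n\to\infty$. The bound is uniform in the graph, so it passes to infinite volume limits of the dynamics. The static version excludes reconstruction from random sets even when their density tends to one.

\begin{thm}[No reconstruction from dense random sets]\label{t.clue}
Let $q\in[1,q_0]$ and $t\in(0,1)$. Let $\cU$ contain each edge with probability $1-t$, independently of everything else. Then
$$
\E\big[\clue(f_n\,|\,\cU)\big]\le C\big(\eta_{n,L}+n^{-c}\,t^{-1/2}\big).
$$
\end{thm}

Both theorems follow from one inequality. Let $\cE(g):=\sum_e\mu\big[\Var(g\,|\,\omega_{e'}:e'\neq e)\big]$ be the Dirichlet form of the dynamics. An \emph{$(m,\alpha)$-crossing function at scale $n$} is a $[0,1]$-valued function of the indicators of horizontal or vertical crossings of $m$ lattice rectangles in $[-n,n]^2$, all of whose sides have length at least $\alpha n$.

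\begin{thm}[Crossings are uncorrelated with functions of low energy]\label{t.main}
Let $q\in[1,q_0]$ and let $f$ be an $(m,\alpha)$-crossing function at scale $n$. Then every function $g$ of the configuration satisfies
$$
|\Cov_\mu(f,g)|\le C_{m,\alpha}\Big(\eta_{n,L}\,\|g\|_{L^2(\mu)}+n^{-c}\,\cE(g)^{1/2}\Big).
$$
\end{thm}

Our $q_0$ is close to $1$, and we do not reach the FK-Ising value $q=2$. Some restriction on $q$ should be necessary: for $q>2$, the number of open edges is expected to violate this inequality. See Section~\ref{s.open}.

\subsection{Marked clusters and the Harris criterion}

Put $\eps:=1-1/q$, and \emph{mark} each cluster independently with probability $\eps$. Given the marked clusters, the rest of the configuration is Bernoulli percolation. This colouring property is due to Bollob\'as, Grimmett and Janson \cite{BGJ} and underlies the Chayes--Machta algorithm \cite{CM}. It cannot be used directly, since a marked cluster may itself cross the box.

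We therefore reveal only the marked clusters of diameter less than $r$, where $r$ is slightly smaller than $n$. The conditional law is then a product measure tilted by $q$ to the number of large clusters. This tilt is of size $n^{o(1)}$, and it is computed by an algorithm of low revealment, so the Schramm--Steif inequality can absorb it. It remains to show that the conditioning has not given away the crossing.

\begin{thm}[Small marked clusters have no clue]\label{t.marks}
Let $q\in[1,q_0]$, consider the critical measure on $\Z^2$, and let $\cI_r$ be the collection of all marked clusters of diameter less than $r$. If $f$ is an $(m,\alpha)$-crossing function at scale $n$, and $1\le r\le n$, then
$$
\Var\big(\E[f\,|\,\cI_r]\big)\le C_{m,\alpha}\,(r/n)^{c}.
$$
\end{thm}

The marked clusters of size about $b$ can be found by revealing an $O(\eps)$ fraction of the boxes of that size. Such a box influences the crossing only through the annuli that surround it. If an annulus of aspect ratio $K$ transmits a fraction $o(1/K)$ of this influence, then the squared influences of the $(n/b)^2$ boxes have a small sum. This is the criterion of Harris \cite{Ha} for the irrelevance of disorder. The difficulty is that the transmission has to be bounded in the presence of all the boxes revealed earlier. For $q$ close to $1$ we do this by induction. Small transmission at lower scales implies small clue (Section~\ref{s.clue}), and small clue implies small transmission at the next scale (Section~\ref{s.induction}). The main theorems are derived in Section~\ref{s.proofs}.

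Several ingredients have precedents. Conditioning to obtain a product measure, and then bounding the variance of the conditional crossing probability, is the scheme used for continuum percolation in \cite{ABGM,AGMT}. Our transmission coefficient is a conditional relative of the mixing rate of Duminil-Copin and Manolescu \cite{DM}. The four-arm estimate adapts Garban's appendix to \cite{SSm}, using the number of crossing clusters as in van den Berg and Nolin \cite{BN}. Results of Harris type for FK models with \emph{independent} bond disorder are in \cite{AM}, for vanishing disorder, and in \cite{OAI}, for $q=2$ and fixed weak disorder. Here the disorder lives on all scales and is a part of the configuration itself.

\subsection{The FK random cluster model}\label{ss.FK}

Distances and diameters are taken in the sup norm, and \emph{dyadic} means belonging to $\{1,2,4,\dots\}$. Let $\Lambda_a(x)$ be the vertex set of $x+[-a,a]^2$, let $\partial\Lambda_a(x)$ be its boundary, and let $B_a(x)$ be its edge set. The annulus $A_{a,b}(x)$ is the edge set $B_b(x)\setminus B_a(x)$. We omit $x$ when $x=0$.

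For a finite edge set $D$, let $\partial D$ be the set of vertices incident both to $D$ and to its complement. For a partition $\xi$ of $\partial D$, the critical FK measure on $\{0,1\}^D$ is
$$
\phi_D^\xi(\omega)\propto p^{|\omega|}(1-p)^{|D|-|\omega|}\,q^{k^\xi(\omega)},\qquad p=\frac{\sqrt q}{1+\sqrt q}\,.
$$
Here $|\omega|$ is the number of open edges, and $k^\xi(\omega)$ is the number of clusters after each class of $\xi$ is identified to a point. The free measure $\phi_D^0$ has no identifications. In the wired measure $\phi^1_D$, all of $\partial D$ is one class. We always assume $1\le q\le2$. Given the other edges, an edge is open with probability $p$ or $1-p$. Hence
\begin{equation}\label{e.dirichlet}
\cE(g)=p(1-p)\sum_e\mu\big[(\nabla_eg)^2\big],
\end{equation}
where $\nabla_eg$ is the change in $g$ when $e$ is switched from closed to open.

We use the domain Markov property, the FKG inequality, the comparison of boundary conditions, and the monotonicity of the free measure in the graph; see \cite{Gr}. They all hold with edge-dependent parameters in $[0,1]$, and therefore after conditioning on the states of some edges. We need two deeper facts.
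\begin{itemize}
\item By \cite{DST}, the measures $\phi_D^\xi$ converge as $D\uparrow\Z^2$ to a measure $\phi$ that does not depend on the boundary conditions and has only finite clusters. So $\phi$ is self-dual and invariant under the lattice symmetries.
\item By \cite[Theorem 1]{KST}, for any invariant positively associated measure, the probability of crossing a rectangle the long way is at least a universal increasing homeomorphism, depending only on the aspect ratio, of the probability of crossing it the short way. Hence $\phi$ and its dual satisfy box-crossing lower bounds that are \emph{uniform in $q\in[1,2]$}.
\end{itemize}
Unless stated otherwise, $\p$, $\E$ and $\Var$ refer to $\phi$ together with any auxiliary randomness.

A \emph{region} $Q$ is either an annulus, whose two \emph{sides} are its inner and outer boundaries, or a lattice rectangle with a chosen pair of opposite sides. Its \emph{width} is the distance between the two sides. Let $N(Q)$ be the number of clusters of $\omega|_Q$ meeting both sides, and let $N_{a,b}(x):=N(A_{a,b}(x))$.

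By the facts above and finite energy, we can fix an absolute constant $c_0\in(0,1/2)$ with the following properties, for all $q\in[1,2]$.
\begin{itemize}
\item For each integer $s\ge1$, the event $H_s:=\{N_{12s,14s}=0\}$ has $\phi$-probability at least $2c_0$.
\item So does the event $O_s$ that $[-14s,14s]\times[12s,14s]$ and its three rotations about the origin are all crossed the long way.
\item The following bound holds for all $a<64$:
\begin{equation}\tag{$\RSW_a$}
\phi^1_{A_{a,2a}}(N_{a,2a}=0)\ge c_0 .
\end{equation}
\end{itemize}
The bound $(\RSW_a)$ for larger $a$, with the same $c_0$, will be part of our induction. Set $c_1:=-\log_2(1-c_0)\in(0,1)$. Constants $C$ are absolute unless a dependence is indicated.

\section{Boundary conditions under partial information}\label{s.bc}

A \emph{pinning} $y$ prescribes the states of finitely many edges. We write $\phi_D^\xi(\cdot\,|\,y)$ for the measure conditioned on the part of $y$ that lies in $D$. An \emph{exploration} queries a bounded number of edges of $\omega\sim\phi$, one at a time, choosing each from the previous answers and from independent randomness. Its outcome $Y$ produces a pinning $y$. The conditional law of $\omega$ given $Y$ is $\phi(\cdot\,|\,y)$, and its restriction to $D$ is a mixture of the measures $\phi_D^\xi(\cdot\,|\,y)$.

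\begin{lemma}[Exploring reduces the effect of the boundary]\label{l.explore}
For any exploration and any increasing function $u$ on $\{0,1\}^D$,
$$
\E\,\phi_D^1(u\,|\,y)\le\phi_D^1(u)\qquad\text{and}\qquad \E\,\phi_D^0(u\,|\,y)\ge\phi_D^0(u).
$$
\end{lemma}

\begin{proof}
Let $y$ be the current pinning and $e$ the next edge. If $e\notin D$, then $\phi_D^1(u\,|\,y)$ does not change. If $e\in D$, then $e$ is open with conditional probability at most $\phi_D^1(\omega_e=1\,|\,y)$, and the new value of $\phi_D^1(u\,|\,y)$ is at least as large when $e$ is open as when it is closed. So $\phi_D^1(u\,|\,y)$ is a supermartingale. In the same way, $\phi_D^0(u\,|\,y)$ is a submartingale.
\end{proof}

The next lemma is a version of the usual mixing argument that allows pinned edges.

\begin{lemma}[Screening]\label{l.screen}
Let $\pi$ be the free FK measure on a finite graph $G$, with $q\ge1$ and edge parameters in $[0,1]$. Let $\pi^\xi$ be the measure with identifications given by a partition $\xi$ of a vertex set $T$. Let $S$ be an edge set, and let $U\ge0$ be a function of $\omega_S$. Let $\cC$ be the union of the open clusters of the endpoints of $S$.
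\begin{itemize}
\item[{\bf (1)}] If the event $H\subseteq\{\cC\cap T=\emptyset\}$ is determined by $\cC$ and the states of the edges touching it, then
$\pi^\xi(U)\,\pi(H)\ge\pi(U)\,\pi^\xi(H)$.
\item[{\bf (2)}] If all parameters lie in $(0,1)$ and $h:=\pi^\xi(\cC\cap T=\emptyset\,|\,\omega_S\equiv1)>0$, then
$h\,\pi(U)\le\pi^\xi(U)\le h^{-1}\pi(U)$.
\end{itemize}
\end{lemma}

\begin{proof}
The density $w$ of $\pi^\xi$ with respect to $\pi$ is a constant multiple of $q^{k^\xi-k^0}$. It is increasing, and it depends only on the connections between vertices of $T$. For a subgraph $G'$, let $\pi_{G'}$ be the free measure on $G'$ with the same parameters, with all other edges declared closed. Set $m_0:=\pi_{G\setminus S}(w)$. Comparison of boundary conditions gives $\pi(w\,|\,\omega_S)\ge m_0$, so $\pi^\xi(U)\ge m_0\pi(U)$.

Now condition on $\cC$ and on the edges touching it. The other edges form a graph $G'\subseteq G\setminus S$ and have law $\pi_{G'}$. If $\cC\cap T=\emptyset$, then $w$ depends only on these edges, and its conditional mean is $\pi_{G'}(w)\le m_0$. Hence $\pi^\xi(H)\le m_0\pi(H)$, which proves (1).

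For (2), set $m_1:=\pi(w\,|\,\omega_S\equiv1)$. Then $m_0\le\pi(w\,|\,\omega_S)\le m_1$, and so $m_0\le1\le m_1$. The previous paragraph, applied to $\pi(\cdot\,|\,\omega_S\equiv1)$, gives $h\le m_0/m_1$. Thus $m_0\ge h$ and $m_1\le h^{-1}$.
\end{proof}

For an edge set $S$, let $S^{+d}$ be the set of edges both of whose endpoints are within distance $d$ of an endpoint of $S$.

\begin{lemma}[Consequences of the crossing bound]\label{l.rsw}
Let $R$ be dyadic, and assume $(\RSW_a)$ for all dyadic $a\le R$. Then the following hold for such $a$.
\begin{itemize}
\item[{\bf (1)}] $\phi^\xi_{A_{a,2a}}(N_{a,2a}\ge k)\le(1-c_0)^k$ for all $\xi$ and $k$. Also, $\phi^1_{A_{a,b}}(N_{a,b}\ge1)\le(a/b)^{c_1}$ for dyadic $b\in(a,2R]$.
\item[{\bf (2)}] If $U\ge0$ depends on $B_a$, then $c_0^2\,\phi(U)\le\phi^\xi_{B_{2a}}(U)\le c_0^{-2}\phi(U)$ for all $\xi$. If also $U'\ge0$ depends on the complement of $B_{2a}$, then $\phi(UU')\le c_0^{-2}\phi(U)\phi(U')$.
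\item[{\bf (3)}] If $S\subseteq B_{JR}$, the function $U\ge0$ depends on $S^{+R}$, and $D\supseteq S^{+7R}$, then $\phi_D^\xi(U)\le C_J\,\phi(U)$ for all $\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Explore, within the annulus, the clusters of the inner boundary vertices one by one. After any number of clusters have been completed, the unexplored edges are dominated by $\phi^1_{A_{a,2a}}$. So they contain another crossing with probability at most $1-c_0$. For the second bound, split $A_{a,b}$ into dyadic annuli.

(2) Apply Lemma~\ref{l.screen}~(2) with $G=B_{2a}$, $S=B_a$ and $T=\partial\Lambda_{2a}$. Here $h\ge c_0$, so any two boundary conditions give expectations of $U$ within a factor $c_0^{-2}$. The domain Markov property gives both claims.

(3) Cover the vertices at distance exactly $4R$ from $S$ by at most $C(J+4)^2$ boxes $\Lambda_R(x)$ centred at such vertices. The annuli $A_{R,2R}(x)$ lie in $D\setminus S^{+R}$, and any path from $S^{+R}$ to $\partial D$ crosses one of them. By FKG and comparison, Lemma~\ref{l.screen}~(2) applies to $S^{+R}$ with $h\ge c_0^{C(J+4)^2}$.
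\end{proof}

We will also use the following deterministic bound, for dyadic $r\ge8$:
\begin{equation}\label{e.large}
\#\{\text{clusters of diameter at least $r$ meeting }\Lambda_{r/8}(x)\}\le N_{r/8,r/4}(x).
\end{equation}

\section{Small transmission implies small clue}\label{s.clue}

\subsection{Smoothed observables and sparse explorations}

We average over translations, to suppress the influence of boxes near the boundary of a region.

\begin{definition}[Observables]
An \emph{$R$-observable with $m$ regions} is a function
$$
F=\frac1{|\Lambda_s|}\sum_{x\in\Lambda_s}\Phi\big(N(Q_1+x),\dots,N(Q_m+x)\big),
$$
where $s\ge R$, the function $\Phi$ takes values in $[0,1]$, and each region $Q_i$ has width at least $2R$. We call $F$ the \emph{$s$-average} of $\Phi(N(Q_1),\dots,N(Q_m))$.
\end{definition}

Fix a centre $v$. Let $\xi_a$ be the partition of $\partial\Lambda_a(v)$ given by open connections in $B_a(v)$. The \emph{outer data} $\cO_a$ consist of $\xi_a$ and the configuration outside $B_a(v)$. Note that $\cO_a$ determines $\cO_b$ for $b\ge a$.

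\begin{lemma}[Regularity]\label{l.reg}
Let $F$ be an $R$-observable with $m$ regions and let $1\le a<R$. If $\omega$ and $\omega'$ have the same outer data $\cO_a$, then
$$
|F(\omega)-F(\omega')|\le \frac{12ma}{R}\,\one\{N_{a,R}(v)\ge1\}.
$$
\end{lemma}

\begin{proof}
If $\Lambda_a(v)$ avoids the boundary of a region $Q$, then it is disjoint from $Q$ or interior to it, and $N(Q)$ is determined by $\cO_a$. The boundary of $Q_i$ lies on at most eight lines. So the fraction of $x\in\Lambda_s$ for which $N(Q_i+x)$ can change is at most $8(2a+1)/(2s+1)\le12a/R$. Moreover, a change requires a crossing cluster of $\omega$ or $\omega'$ to meet $\Lambda_a(v)$. This cluster has diameter at least $2R$, so it crosses $A_{a,R}(v)$, where the two configurations agree.
\end{proof}

Next we realize the marks in a way that allows them to be found cheaply. Declare each vertex a \emph{seed} with probability $\eps=1-1/q$, independently of everything else. Order $\Z^2$ lexicographically. A cluster is marked if its smallest vertex is a seed. Given $\omega$, the marks are independent, as required.

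For dyadic $\ell$, call $v$ \emph{$\ell$-alive} if its cluster in $\omega|_{B_\ell(v)}$ reaches $\partial\Lambda_\ell(v)$ and has $v$ as its smallest vertex. An $\ell$-alive vertex is also alive at all smaller radii. Call the pair $(v,b)$, for dyadic $b$, \emph{active} if $v$ is a seed and either $b=1$ or $v$ is $(b/2)$-alive.

\begin{definition}[Sparse explorations]
A \emph{schedule} is a finitely supported map $\rr:\Z^2\to\{0,1,2,4,\dots\}$. Its \emph{range} is $\max\rr$. The exploration $Y_\rr$ looks at the seeds in the support of $\rr$. Then it goes through the pairs $(v,b)$ with dyadic $b\le\rr(v)$, in a fixed order with $b$ non-decreasing, and reveals $B_b(v)$ whenever the pair is active.
\end{definition}

Whether $(v,b)$ is active is known from the earlier steps at $v$, so this is an exploration. The state before any step is $Y_{\rr'}$ for a deterministic schedule $\rr'$, together with seeds not yet used.

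Suppose a seed $v$ is the smallest vertex of a cluster of diameter less than $\rr(v)$. Take the least dyadic $b$ such that the cluster lies in $\Lambda_{b-1}(v)$. Then $(v,b)$ is active, and $B_b(v)$ contains every edge touching the cluster. Therefore
\begin{equation}\label{e.finds}
Y_\rr\text{ determines the marked clusters whose smallest vertex $v$ has }\rr(v)>\text{their diameter}.
\end{equation}

For $\ell\ge8$, two $\ell$-alive vertices of $\Lambda_{\ell/8}$ cannot be connected in $B_{\ell/4}$, and each is connected to $\partial\Lambda_{\ell/4}$. So their number is at most $N_{\ell/8,\ell/4}$. If $(\RSW_a)$ holds for dyadic $a\le R$, then translation invariance and Lemma~\ref{l.rsw}~(1) give
\begin{equation}\label{e.active}
\p\big[(v,b)\text{ is active}\big]\le C\eps\,b^{-2}\qquad\text{for all dyadic }b\le R.
\end{equation}

\subsection{Transmission through an annulus}

Let $K\ge2^{12}$ be a dyadic constant, to be fixed in Subsection~\ref{ss.close}. For dyadic $\rho$, let $D=A_{\rho,K\rho}$. Let $F^{\rm col}_\rho$ and $F^{\rm arm}_\rho$ be the $\rho$-averages of the indicators of
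$$
\{N_{4\rho,8\rho}=0,\ N_{K\rho/4,K\rho/2}=0\}\qquad\text{and}\qquad\{N_{10\rho,K\rho/8}\ge2\},
$$
respectively. The first event says that two collars of $D$ are not crossed. The second is a four-arm event between the collars. For a pinning $y$, define
\begin{equation}\label{e.tau}
\theta_\rho(y):=\frac{\phi_D^1(F^{\rm col}_\rho\,|\,y)}{\phi_D^0(F^{\rm col}_\rho\,|\,y)}\in[0,1],\qquad
\tau_\rho(y):=2\big(1-\theta_\rho(y)\big)+\phi_D^0(F^{\rm arm}_\rho\,|\,y),
\end{equation}
with $0/0:=0$. Both quantities depend only on the part of $y$ in $D$.

Let $\pi=\phi^0_{B_{L'}}(\cdot\,|\,y)$ for a large $L'$. Under $\pi$, the law of the edges outside $B_a$, given those inside, depends only on $\xi_a$. Hence $(\xi_a)_{a\ge1}$ is a Markov chain. We now bound its contraction coefficients.

\begin{lemma}[Transmission]\label{l.trans}
For every boundary condition $\zeta$ on $D$,
\begin{equation}\label{e.armbc}
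\big|\phi_D^\zeta(F^{\rm arm}_\rho\,|\,y)-\phi_D^0(F^{\rm arm}_\rho\,|\,y)\big|\le1-\theta_\rho(y).
\end{equation}
Under $\pi$, the conditional laws of $\xi_{K\rho}$ given any two possible values of $\xi_\rho$ are at total variation distance at most $\tau_\rho(y)$.
\end{lemma}

\begin{proof}
Write $\theta=\theta_\rho(y)$, and let $H^x$ be the collar event translated by $x\in\Lambda_\rho$. Apply Lemma~\ref{l.screen}~(1) to $G=D$ with the pinning $y$, with $T=\partial D$, $S=A_{8\rho,K\rho/4}(x)$ and $H=H^x$. The support of $F^{\rm arm}_\rho$ lies in $S$ for every $x$. Average over $x$, and use that $F^{\rm col}_\rho$ is decreasing. We get $\phi_D^\zeta(U\,|\,y)\ge\theta\,\phi_D^0(U\,|\,y)$ for $U=F^{\rm arm}_\rho$ and for $U=1-F^{\rm arm}_\rho$. This is \eqref{e.armbc}.

Next, let $\pi^\xi$ be the pinned measure on $B_{L'}\setminus B_\rho$ with identifications $\xi$ on $T=\partial\Lambda_\rho$, and let $\pi^0$ be the one with none. Apply Lemma~\ref{l.screen}~(1) with $S=B_{L'}\setminus B_{8\rho}(x)$ and $H=H^x$, and average again. By comparison,
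$$
\pi^\xi(F^{\rm col}_\rho)\ge\phi^1_D(F^{\rm col}_\rho\,|\,y),\qquad \pi^0(F^{\rm col}_\rho)\le\phi^0_D(F^{\rm col}_\rho\,|\,y).
$$
Hence $\pi^\xi(U)\ge\theta\,\pi^0(U)$ for every $U\ge0$ depending on the edges outside $B_{9\rho}$. So $\pi^\xi$ and $\pi^{\xi'}$ can be coupled in such a way that, with probability $\theta$, both configurations equal one sample of $\pi^0$ outside $B_{9\rho}$.

Suppose this happens, and that $N_{10\rho,K\rho/8}(x)\le1$ for some $x\in\Lambda_\rho$. Take an open path in $B_{K\rho}$ between two points of $\partial\Lambda_{K\rho}$. If it visits $\Lambda_{10\rho}(x)$, then its first and last crossings of $A_{10\rho,K\rho/8}(x)$ lie in the same cluster of that annulus. So it can be rerouted to avoid $B_{10\rho}(x)\supseteq B_{9\rho}$. Thus the two configurations have the same $\xi_{K\rho}$. The coupling fails with probability at most $1-\theta+\pi^0(F^{\rm arm}_\rho)$, and this is at most $\tau_\rho(y)$ by \eqref{e.armbc}.
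\end{proof}

\subsection{A clue bound for sparse explorations}

For dyadic $\rho\ge64$, consider the statement
\begin{equation}\tag{$\mathrm T_\rho$}
\big(\E\,\tau_\rho(y)^2\big)^{1/2}\le\frac{c_0}{16K}\quad\text{for the pinning $y$ of every schedule of range at most }\rho/64.
\end{equation}
By translation invariance it then holds around every centre. For dyadic $R$, let $\Hyp(R)$ be the statement that $(\RSW_a)$ holds for all dyadic $a\le R$, and $(\mathrm T_\rho)$ for all dyadic $\rho\in[64,R]$. Put $\lambda:=8K$, and choose $\gamma\in(0,c_1/2]$ with $\lambda^\gamma\le3/2$.

\begin{proposition}[Harris bound]\label{p.harris}
Assume $\Hyp(R)$. Let $F$ be an $R$-observable with $m$ regions, and let $\rr$ be a schedule with support $W$ and range at most $r\le R$. Then
$$
\Var\big(\E[F\,|\,Y_\rr]\big)\le C_K\,m^2\,\eps\,\frac{|W|}{R^2}\Big(\frac rR\Big)^{2\gamma}.
$$
\end{proposition}

\begin{proof}
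The seeds alone carry no information on $F$. Let $\Delta$ be the increment of the conditional expectation of $F$ at the step $(v,b)$. Since martingale increments are orthogonal, it suffices to prove
\begin{equation}\label{e.increment}
\|\Delta\|_2\le C_K\,m\sqrt\eps\,R^{-1}(b/R)^\gamma,
\end{equation}
and then to sum the squares over $v\in W$ and dyadic $b\le r$. Let $\chi$ be the indicator that $(v,b)$ is active. Always $|\Delta|\le\chi$, so \eqref{e.active} settles the case $b>R/128$. Assume from now on that $b\le R/128$.

\smallskip\noindent\emph{A pointwise bound.} Let $y$ be the pinning before the step, and centre all boxes at $v$. Put $\rho_i:=64b\lambda^i$, and let $I$ be the largest index with $\rho_I\le R/2$. Set
$$
t_i:=\tau_{\rho_i}(y),\qquad \alpha_i:=\phi^1_{A_{\rho_i,R}}(N_{\rho_i,R}\ge1\,|\,y).
$$
We claim that
\begin{equation}\label{e.pointwise}
|\Delta|\le\chi\,\bigg(48m\sum_{i=0}^{I}\frac{\rho_i}R\,\alpha_i\prod_{j=0}^{i-2}t_j+\prod_{j=0}^{I-1}t_j\bigg),
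\end{equation}
where empty products equal one. It is enough to bound by the bracket the oscillation of $\pi(F\,|\,\omega_{B_b})$ over the configurations compatible with $y$, where $\pi=\phi^0_{B_{L'}}(\cdot\,|\,y)$, and to let $L'\to\infty$.

Set $F_{-1}:=F$ and $F_i:=\pi(F\,|\,\cO_{\rho_i})$, so that
$$
F=\sum_{i=0}^I(F_{i-1}-F_i)+F_I.
$$
By Lemma~\ref{l.reg},
$$
|F_{i-1}-F_i|\le24m\,\frac{\rho_i}R\,\one\{N_{\rho_i,R}\ge1\}.
$$
Therefore the conditional mean of $F_{i-1}-F_i$, given any set of edges in $B_{\rho_i}$, has absolute value at most $24m(\rho_i/R)\alpha_i$. This handles $i=0$. For $i\ge1$, the difference $F_{i-1}-F_i$ is determined by $\cO_{\rho_{i-1}}$. So its conditional mean given $B_{\rho_{i-1}}$ is a function of $\xi_{\rho_{i-1}}$. By the Markov property and Lemma~\ref{l.trans}, each passage from $\xi_{\rho_{j+1}}$ back to $\xi_{\rho_j}$ multiplies the oscillation of such a function by at most $t_j$. This gives the $i$th term of \eqref{e.pointwise}. The same argument for $F_I\in[0,1]$ gives the last term.

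\smallskip\noindent\emph{Taking expectations.} The pinning $y$ comes from a schedule of range at most $b$. Whether an edge is pinned therefore depends only on the seeds and edges within distance $2b$ of it. It follows that
\begin{itemize}
\item $\chi$ depends only on the seeds and edges in $B_{\rho_0/4}$;
\item $t_j$ depends only on those in $A_{\rho_j/2,\,\rho_{j+1}/4}$;
\item $\alpha_i$ depends only on those outside $B_{\rho_i/2}$.
\end{itemize}
In each term of \eqref{e.pointwise}, consecutive factors are thus separated by an annulus of aspect ratio two. After integrating out the seeds, Lemma~\ref{l.rsw}~(2) splits the $L^2$-norm of the product, at the cost of a factor $c_0^{-1}$ for each separation.

We have $\|\chi\|_2\le C\sqrt\eps/b$ by \eqref{e.active}, and $c_0^{-1}\|t_j\|_2\le(2\lambda)^{-1}$ by $(\mathrm T_{\rho_j})$. By Lemmas~\ref{l.explore} and~\ref{l.rsw}~(1), $\E\alpha_i^2\le\E\alpha_i\le(\rho_i/R)^{c_1}$. So the $i$th term has norm at most
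$$
C_K\,m\,\frac{\sqrt\eps}b\,(2\lambda)^{-i}\Big(\frac{\rho_i}R\Big)^{1+\gamma}\le C_K\,m\,\frac{\sqrt\eps}R\Big(\frac bR\Big)^\gamma\Big(\frac34\Big)^i .
$$
The last term has norm at most $C\sqrt\eps\,b^{-1}(2\lambda)^{-I}$. Since $2\ge\lambda^\gamma$ and $\lambda^{-I}\le C_Kb/R$, this is at most $C_K\sqrt\eps\,R^{-1}(b/R)^\gamma$. Summing proves \eqref{e.increment}.
\end{proof}

\section{Small clue implies small transmission}\label{s.induction}

\subsection{Colouring and the effect of the boundary}

We need the colouring property of \cite{BGJ,CM} in a form where only some clusters may be marked.

\begin{lemma}[Colouring]\label{l.colour}
Consider the FK measure on a finite graph, possibly with identifications. Call a cluster eligible or not by a rule that depends only on that cluster, and mark each eligible cluster independently with probability $\eps$. Given the marked clusters, the law of the edges not touching them is Bernoulli$(p)$ percolation, reweighted by $q$ to the number of ineligible clusters.
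\end{lemma}

\begin{proof}
In the joint weight of the configuration and the marks, an eligible unmarked cluster contributes $q(1-\eps)=1$, and an ineligible cluster contributes $q$. The factors of the marked clusters and of the edges touching them are fixed by the conditioning.
\end{proof}

For a collection $\cI$ of clusters of $\omega$, let $\sP_\cI$ be the product measure in which the edges touching $\cI$ keep their states, and all other edges are open with probability $p$. From now on $\cI$ is the collection of \emph{all} marked clusters. In finite volume, $\sP_\cI$ is the conditional law given $\cI$. Since all clusters of $\phi$ are finite, we can pass to the limit along free boxes to get
\begin{equation}\label{e.mixture}
\E\,\sP_\cI(u)=\phi(u)\qquad\text{for every local function }u.
\end{equation}

\begin{lemma}[Marks and boundary conditions matter little]\label{l.near}
Assume $\Hyp(R)$. Let $F$ be an $R$-observable with at most four regions, depending on an edge set $S\subseteq B_{128KR}$. Let $\cI'$ consist of the marked clusters of diameter less than $R$ that touch $S$. Then:
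\begin{itemize}
\item[{\bf (1)}] $\E\big|\sP_{\cI'}(F)-\phi(F)\big|+\E\big|\sP_{\cI}(F)-\phi(F)\big|\le C_K\sqrt\eps$;
\item[{\bf (2)}] $|\phi_D^\xi(F)-\phi(F)|\le C_K\sqrt\eps$ for every finite $D\supseteq S^{+7R}$ and every $\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $X:=\sP_{\cI'}(F)$. It is a function of the seeds and of the edges in $S^{+R}$. Work first under $\phi_D^\xi$, with the clusters marked after the identifications. By \eqref{e.large} and Lemma~\ref{l.rsw}~(1), the expected number of clusters of diameter at least $R$ touching $S$ is at most $C_K$. (For $R<8$, count vertices instead.) So, outside an event of probability $C_K\eps$, none of them is marked, and $\sP_\cI(F)=X$. As $\sP_\cI(F)$ is the conditional mean of $F$ given $\cI$, we obtain
\begin{equation}\label{e.X}
\phi_D^\xi\big|\phi_D^\xi(F\,|\,\cI')-X\big|\le C_K\eps .
\end{equation}
This involves only local variables, so it also holds for $\phi$. The count of large clusters also gives $\p[\sP_\cI(F)\ne X]\le C_K\eps$ under $\phi$.

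By \eqref{e.finds}, $\cI'$ is determined by $Y_\rr$ for the schedule that equals $R$ on $\Lambda_{129KR}$ and $0$ elsewhere. Proposition~\ref{p.harris} gives $\Var\,\phi(F\,|\,\cI')\le C_K\eps$. This proves (1). For (2), use \eqref{e.X}, then Lemma~\ref{l.rsw}~(3), then (1):
$$
|\phi_D^\xi(F)-\phi(F)|\le C_K\eps+\phi_D^\xi|X-\phi(F)|\le C_K\eps+C_K\,\E|X-\phi(F)|\le C_K\sqrt\eps .
$$
\end{proof}

Let $\bar H_s$ and $\bar O_s$ be the $s$-averages of the indicators of the events $H_s$ and $O_s$ from Subsection~\ref{ss.FK}. They are $R$-observables for $R\le s$. They depend on edges at distance between $11s$ and $15s$ from the origin, and they have $\phi$-mean at least $2c_0$. Moreover,
\begin{equation}\label{e.HO}
\bar H_s\le\one\{N_{10s,15s}=0\},\qquad \bar O_s\le\one\{\text{an open circuit in $B_{15s}$ surrounds }\Lambda_{10s}\}.
\end{equation}

\subsection{A four-arm estimate}

The following argument is that of \cite[Appendix B]{SSm} and \cite{BN}, run under the product measure $\sP_\cI$.

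\begin{lemma}[Four arms]\label{l.four}
Let $\rho=64R$. Assume $\Hyp(R)$, and assume $(\RSW_a)$ for all dyadic $a\le K\rho$. Then
$$
\phi(N_{10\rho,K\rho/8}\ge2)\le C\,K^{-1-c_1/2}+C_K\sqrt\eps,
$$
where $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
Let $u:=K\rho/32$ and $\cX:=32\rho\Z^2\cap\Lambda_{u/4}$, so that $|\cX|\ge K^2/C$. For $x\in\cX$, call $B_{15\rho}(x)$ the \emph{core} of $x$. The cores are disjoint and lie in $B_u$. Let $H(x)$ and $O(x)$ be the two events in \eqref{e.HO}, with $s=\rho$, translated by $x$. Let $E(x):=\{N_{10\rho,4u}(x)\ge2\}$.

Write $\sP=\sP_\cI$. Call $x$ \emph{good} if $\sP(H(x))\ge c_0$ and $\sP(O(x))\ge c_0$. By Lemma~\ref{l.near}~(1), each $x$ is good with probability at least $1-C_K\sqrt\eps$. For good $x$, set
$$
X_x:=\frac{\one_{H(x)}}{\sP(H(x))}-\frac{\one_{O(x)}}{\sP(O(x))}\,.
$$
This function depends only on the core of $x$, and it satisfies $\sP(X_x)=0$ and $\sP(X_x^2)\le2/c_0$.

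Let $Z\le N_{u,2u}$ be the number of clusters of $\omega|_{B_{2u}}$ meeting both $\Lambda_u$ and $\partial\Lambda_{2u}$. It is decreasing in the edges of $B_u$. Let $Z_x^0$ and $Z_x^1$ be its values after closing, respectively opening, all of $B_{10\rho}(x)$. Then $Z=Z_x^0$ on $H(x)$, and $Z=Z_x^1$ on $O(x)$. Also $Z_x^0-Z_x^1\ge\one_{E(x)}$, because $\Lambda_{2u}\subseteq\Lambda_{4u}(x)$. The Harris--FKG inequality in the edges of $B_u$ gives
$$
\sP(ZX_x)\ge\sP(Z_x^0)-\sP(Z_x^1)\ge\sP(E(x)).
$$

Let $V_x$ be the indicator that $\Lambda_{15\rho}(x)$ is connected to $\partial\Lambda_u$. It does not depend on the core of $x$. When $V_x=0$, neither does $Z$. Hence $\sP(ZX_x)=\sP(ZX_xV_x)$.

Now reveal all edges of $B_{2u}$ outside the cores. Then, as long as possible, reveal a core that is joined to $\partial\Lambda_u$ by revealed open edges. The cores revealed are exactly those with $V_x=1$. Since $\sP$ is a product measure, the variables $X_x$ of the good cores met in this process are martingale differences. By Cauchy--Schwarz,
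$$
\sum_{x\text{ good}}\sP(E(x))\le\sP\Big(Z\sum_{x\text{ good}}X_xV_x\Big)\le\Big(\sP(Z^2)\,\frac2{c_0}\sum_{x\in\cX}\sP(V_x)\Big)^{1/2}.
$$
Take expectations, using Cauchy--Schwarz again and \eqref{e.mixture}. By Lemma~\ref{l.rsw}~(1), $\phi(Z^2)\le C$ and $\phi(V_x)\le\phi(N_{16\rho,u/2}\ge1)\le CK^{-c_1}$. We get
$$
|\cX|\big(\phi(E(0))-C_K\sqrt\eps\big)\le C\,|\cX|^{1/2}K^{-c_1/2},
$$
as required.
\end{proof}

\subsection{Closing the induction}\label{ss.close}

\begin{proposition}[All scales are good]\label{p.all}
There are absolute constants $K$ and $\eps_0>0$ such that, if $\eps\le\eps_0$, then $\Hyp(R)$ holds for all dyadic $R$.
\end{proposition}

\begin{proof}
With the constant $C$ of Lemma~\ref{l.four}, fix $K$ so large that $CK^{-1-c_1/2}\le c_0/(32K)$. The conditions on $\eps$ below will depend only on $K$.

The statement $\Hyp(32)$ holds by the choice of $c_0$. Let $\rho\ge64$ be dyadic, and assume $\Hyp(\rho/2)$. We prove $\Hyp(\rho)$ by applying the previous results with $R=\rho/64$.

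\smallskip\noindent\emph{The crossing bound.} Let $a\in[\rho,K\rho]$ be dyadic and put $s=a/8\ge8R$. By \eqref{e.HO} and Lemma~\ref{l.near}~(2),
$$
\phi^1_{A_{a,2a}}(N_{a,2a}=0)\ge\phi^1_{A_{a,2a}}(\bar H_s)\ge2c_0-C_K\sqrt\eps\ge c_0
$$
for small $\eps$. Thus $(\RSW_a)$ holds for all dyadic $a\le K\rho$.

\smallskip\noindent\emph{The transmission bound.} Take a schedule of range at most $R$, and let $D=A_{\rho,K\rho}$. Restricting the schedule to $\Lambda_{2K\rho}$ does not change the pinning in $D$, so we assume that it is supported there. By Proposition~\ref{p.harris}, both $\phi(F^{\rm col}_\rho\,|\,y)$ and $\phi(F^{\rm arm}_\rho\,|\,y)$ have variance at most $C_K\eps$.

By FKG, $\phi(F^{\rm col}_\rho)\ge c_0^2$. So, outside an event of probability $C_K\eps$,
$$
\phi_D^0(F^{\rm col}_\rho\,|\,y)\ge\phi(F^{\rm col}_\rho\,|\,y)\ge c_0^2/2 .
$$
By Lemma~\ref{l.explore} and Lemma~\ref{l.near}~(2),
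$$
\E\big[\phi_D^0(F^{\rm col}_\rho\,|\,y)-\phi_D^1(F^{\rm col}_\rho\,|\,y)\big]\le\phi_D^0(F^{\rm col}_\rho)-\phi_D^1(F^{\rm col}_\rho)\le C_K\sqrt\eps .
$$
The variable in the expectation is non-negative. Together, these two bounds give $\E[1-\theta_\rho(y)]\le C_K\sqrt\eps$. By \eqref{e.tau} and \eqref{e.armbc},
$$
\tau_\rho(y)\le3\big(1-\theta_\rho(y)\big)+\phi(F^{\rm arm}_\rho\,|\,y).
$$
The last term has mean $\phi(N_{10\rho,K\rho/8}\ge2)$, by translation invariance. Lemma~\ref{l.four} and the choice of $K$ now yield
$$
\|\tau_\rho(y)\|_2\le\frac{c_0}{32K}+C_K\eps^{1/4}\le\frac{c_0}{16K}
$$
for small $\eps$. This is $(\mathrm T_\rho)$.
\end{proof}

\section{Proofs of the main results}\label{s.proofs}

From now on $K$ and $\gamma$ are fixed and $\eps\le\eps_0$, so the preceding results hold at all scales. We will decrease $\eps_0$ twice more, in an absolute way, and then take $q_0:=1/(1-\eps_0)$. Throughout, $f$ is an $(m,\alpha)$-crossing function at scale $n$. Constants $C$ may depend on $m$ and $\alpha$.

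\subsection{Proof of the small clue theorem for marked clusters}

We first record a standard continuity estimate, which lets us replace $f$ by an observable.

\begin{lemma}[Small translations]\label{l.shift}
The $s$-average $F$ of $f$ satisfies $\phi|f-F|\le Cs/n$.
\end{lemma}

\begin{proof}
It suffices to show that moving one side of a rectangle by one unit changes its crossing event with probability at most $C/n$, when both side lengths are of order $n$. By symmetry and self-duality, we only need to treat the event $E_0$ that $[0,w]\times[0,h]$ is crossed horizontally and $[0,w+1]\times[0,h]$ is not.

Let $E_j$ be the translate of $E_0$ by $j$ units to the left, for $0\le j\le w/2$. On $E_j$, some cluster of the half-strip $[0,\infty)\times[0,h]$ touches its left side and has largest first coordinate exactly $w-j$. Hence $\sum_j\one_{E_j}\le N(Q)$, where $Q=[0,\lfloor w/2\rfloor]\times[0,h]$ is crossed horizontally.

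The crossing clusters of $Q$ are separated by dual crossings. So they are not connected even in the vertical strip $[0,\lfloor w/2\rfloor]\times\Z$. Cover the vertical midline of $Q$ by boundedly many boxes $\Lambda_a(x)$, with $a$ dyadic and $\Lambda_{2a}(x)$ inside this strip. Then $N(Q)\le\sum_xN_{a,2a}(x)$, which has bounded mean. Since all the $E_j$ have the same probability, $\phi(E_0)\le C/n$.
\end{proof}

Let $M\ge\max(4,2/\alpha)$ and let $r$ be dyadic. Let $n_1$ and $n_2$ be the least dyadic numbers that are at least $Mn$ and $M^2n$, respectively. Call a cluster \emph{frozen} if it is not contained in $\Lambda_{n_2-1}$, or if it is marked and has diameter less than $r$. Let $\sG$ be the subgraph of $\Z^2$ induced by the vertices of the other clusters. Let $\cG$ be the $\sigma$-algebra generated by the frozen clusters and their marks. It determines $\sG$ and the states of all edges outside $\sG$.

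Given the clusters not contained in $\Lambda_{n_2-1}$, the rest of the configuration has the free FK law. So, by Lemma~\ref{l.colour}, the conditional law of the edges of $\sG$ given $\cG$ is
\begin{equation}\label{e.nu}
\nu=\psi\,\sP,\qquad \psi=\frac{q^{N}}{\sP(q^{N})}\,.
\end{equation}
Here $\sP$ is Bernoulli$(p)$ percolation on $\sG$, and $N$ is the number of its clusters of diameter at least $r$. This is true both for $\phi$ and for any finite volume measure whose graph contains $B_{2n_2}$. In both cases, $\sG$ and $\nu(f)$ are the same functions of the seeds and of $\omega|_{B_{n_2}}$.

\begin{proposition}[Frozen clusters have no clue]\label{p.frozen}
Under $\phi$,
$$
\E\big|\nu(f)-\phi(f)\big|\le C\big(M^{-c_1}+M^4(r/n)^\gamma\big).
$$
\end{proposition}

\begin{proof}
We may assume $r\le n/M$, since otherwise the bound is trivial. Let $R$ be the largest dyadic number not exceeding $n/M$. Let $Y$ be the exploration whose schedule equals $r$ on $\Lambda_{n_2}$ and $0$ elsewhere, and let $y$ be its pinning. Let $Y'$ be the exploration, within $B_{n_2}$, of all clusters of $\partial\Lambda_{n_2}$. By \eqref{e.finds}, the conditional expectation $\nu(f)$ is determined by $(Y,Y')$. Hence
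$$
\E|\nu(f)-\phi(f)|\le\E\big|\E[f\,|\,Y,Y']-\E[f\,|\,Y]\big|+\E\big|\E[f\,|\,Y]-\phi(f)\big|.
$$

The $R$-average of $f$ is an $R$-observable. By Lemma~\ref{l.shift} and Proposition~\ref{p.harris}, the second term is at most
$$
CR/n+C(n_2/R)(r/R)^\gamma\le C/M+CM^4(r/n)^\gamma.
$$

For the first term, note that $Y'$ queries no edge of $B_{n_1}$, except with probability $CM^{-c_1}$. When it queries none, both conditional expectations are mixtures of the numbers $\phi^\zeta_{B_{n_1}}(f\,|\,y)$. Apply Lemma~\ref{l.screen}~(1) with $S=B_n$ and $H=\{N_{n,n_1}=0\}$. On $B_n$, every measure $\phi^\zeta_{B_{n_1}}(\cdot\,|\,y)$ is then at least $\phi^1_{B_{n_1}}(H\,|\,y)$ times the free one. So the two mixtures differ by at most $\phi^1_{B_{n_1}}(N_{n,n_1}\ge1\,|\,y)$. By Lemmas~\ref{l.explore} and~\ref{l.rsw}~(1), this has mean at most $CM^{-c_1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.marks}]
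Round $r$ up to a dyadic number, which only increases the variance. We may assume that $n/r$ is large. Take $M=(n/r)^{\gamma/8}$. Since $\cI_r$ is $\cG$-measurable and $0\le f\le1$, we have $\Var(\E[f\,|\,\cI_r])\le\E|\nu(f)-\phi(f)|$. Proposition~\ref{p.frozen} concludes the proof.
\end{proof}

\subsection{Fourier analysis given the frozen clusters}

The Schramm--Steif inequality needs a small revealment for \emph{every} edge of $\sG$. The next lemma will provide it.

\begin{lemma}[Uniform one-arm bound]\label{l.arm}
If $\eps_0$ is small enough, there is an absolute $c_2>0$ such that the following holds for large $n$, whenever $r\ge n/\log n$ and $n_2\le n\log n$. With $\phi$-probability at least $1-1/n$, every vertex $x$ of $\sG$ satisfies
$$
\sP\big(x\text{ is connected in $\sG$ to distance }\sqrt r\,\big)\le n^{-c_2}.
$$
\end{lemma}

\begin{proof}
Fix $x\in\Lambda_{n_2}$. Consider the radii $a=8^j$ with $64\le a\le\sqrt r/2$. Their number $k$ is at least $(\log n)/5$. For each of them, let $X_a:=\sP_{\cI'}(F)$ be the variable of Lemma~\ref{l.near}, with $R=a/64$ and with $F$ equal to $\bar H_{a/8}$ centred at $x$. It depends only on the seeds and edges of $A_{a,2a}(x)$. Call $a$ \emph{bad} if $X_a<c_0$. This has probability at most $C_*\sqrt\eps$, with $C_*$ absolute.

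By Lemma~\ref{l.rsw}~(2), any given $i$ radii are all bad with probability at most $(c_0^{-2}C_*\sqrt\eps)^i$. So at least half of the radii are bad with probability at most $2^k(c_0^{-2}C_*\sqrt\eps)^{k/2}$. This is at most $n^{-4}$ if $\eps_0$ is small. We take a union bound over $x$.

The clusters in $\cI'$ are marked and have diameter less than $r$, so they are frozen. Hence the set of open edges of $\sG$ under $\sP$ is dominated by $\sP_{\cI'}$. By \eqref{e.HO}, the open edges of $\sG$ cross $A_{a,2a}(x)$ with $\sP$-probability at most $1-X_a$. The annuli are disjoint. So, if at most half of the radii are bad, the connection has probability at most $(1-c_0)^{k/2}$.
\end{proof}

We use the following form of \cite[Theorem 1.8]{SS}; its proof is the same for biased bits, see \cite[Subsection 4.3]{GP2}. Let $h$ be a real function of independent Bernoulli$(p)$ bits, determined by a randomized algorithm that queries each bit with probability at most $\delta$. Then its orthonormal Fourier coefficients satisfy $\sum_{|S|=k}\widehat h(S)^2\le\delta k\|h\|_2^2$ for all $k\ge1$. Splitting the sum at $k=\delta^{-1/2}$, we get
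\begin{equation}\label{e.SS}
\sum_{S\ne\emptyset}\frac{\widehat h(S)^2}{|S|}\le2\sqrt\delta\,\|h\|_2^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Choose
$$
M:=\min\big\{(\log n)^{\gamma/20},\ (L/4n)^{1/2}\big\},
$$
and let $r$ be the largest dyadic number not exceeding $n(\log n)^{-1/4}$. We may assume that $M$ is large, since $|\Cov_\mu(f,g)|\le\|g\|_2$ always holds. We have $2n_2\le L$. By Lemma~\ref{l.rsw}~(2), the law of $\omega|_{B_{n_2}}$ under $\mu$ has density at most $c_0^{-2}$ with respect to $\phi$. So the estimates on $\sG$ and $\nu(f)$ transfer to $\mu$ at the cost of this factor. Write
\begin{equation}\label{e.total}
\Cov_\mu(f,g)=\Cov_\mu\big(\nu(f),g\big)+\E_\mu\big[\Cov_\nu(f,g)\big].
\end{equation}
Our choices give $M^4(r/n)^\gamma\le1/M$. By Proposition~\ref{p.frozen}, the first term is at most $CM^{-c_1/2}\|g\|_2$ in absolute value.

\smallskip\noindent\emph{The size of the tilt.} Let $Z:=\nu(q^N)$ and $a:=r/8$. By \eqref{e.large}, $N\le\sum_xN_{a,2a}(x)$, where $x$ runs over $2a\Z^2\cap\Lambda_{2n_2}$. Split these points into nine classes modulo $6a$. Within each class the annuli are disjoint. Decrease $\eps_0$ so that $q_0^9(1-c_0)<1$. Then H\"older's inequality, the domain Markov property and Lemma~\ref{l.rsw}~(1) give
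\begin{equation}\label{e.Z}
\E Z=\E\,q^N\le\exp\big(C(n_2/r)^2\big)\le\exp\big(C(\log n)^{7/10}\big).
\end{equation}
From \eqref{e.nu} and $\sP(q^{2N})\ge\sP(q^N)^2$, we have
\begin{equation}\label{e.psi}
1/\psi\le\sP(q^N)\le Z\qquad\text{and}\qquad\sP(\psi^2)=\nu(\psi)\le Z.
\end{equation}

\smallskip\noindent\emph{An algorithm.} Fix the frozen clusters, and put $h:=(f-\nu(f))\,\psi$. Then $\sP(h)=0$, $\sP(h^2)\le Z$, and $\Cov_\nu(f,g)=\sP(hg)$. Choose a uniformly random translate of the grid of horizontal and vertical lines with spacing $r$. Explore all open clusters of $\sG$ that meet this grid. This finds every cluster of $\sG$ of diameter at least $r$, so it determines $N$. Since $r\le\alpha n$, it also determines $f$, and hence $h$.

An edge is queried only if one of its endpoints is connected to the grid. A given vertex is within distance $\sqrt r$ of the grid with probability $O(r^{-1/2})$. So, on the event of Lemma~\ref{l.arm}, the revealment is at most $\delta:=n^{-c_3}$, for an absolute $c_3\in(0,1)$ and large $n$.

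\smallskip\noindent\emph{Conclusion.} For the Fourier expansion under $\sP$, \eqref{e.psi} gives
$$
\sum_S|S|\,\widehat g(S)^2=p(1-p)\sum_{e\in\sG}\sP\big((\nabla_eg)^2\big)\le Z\,\cE_\nu(g),\qquad \cE_\nu(g):=p(1-p)\sum_{e\in\sG}\nu\big((\nabla_eg)^2\big).
$$
By \eqref{e.dirichlet}, $\E_\mu\cE_\nu(g)\le\cE(g)$. Let $\Omega_0\in\cG$ be the event that the conclusion of Lemma~\ref{l.arm} holds and $Z\le n^{c_3/8}$. On $\Omega_0$, Cauchy--Schwarz and \eqref{e.SS} give
$$
|\Cov_\nu(f,g)|\le\big(2\sqrt\delta\,Z\big)^{1/2}\big(Z\,\cE_\nu(g)\big)^{1/2}\le\sqrt2\,n^{-c_3/8}\,\cE_\nu(g)^{1/2}.
$$
By Lemma~\ref{l.arm}, \eqref{e.Z} and Markov's inequality, $\Omega_0$ fails under $\mu$ with probability at most $Cn^{-c_3/16}$. When it fails, we use $|\Cov_\nu(f,g)|\le\nu(g^2)^{1/2}$. So the second term of \eqref{e.total} has absolute value at most
$$
\sqrt2\,n^{-c_3/8}\,\cE(g)^{1/2}+Cn^{-c_3/32}\,\|g\|_2 .
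$$
Together with the bound on the first term, this proves the theorem.
\end{proof}

\subsection{Proofs of noise sensitivity}

\begin{proof}[Proof of Theorem~\ref{t.NS}]
Let $P_t$ be the semigroup of the dynamics and put $g=P_tf_n$. The covariance in the statement equals $\Cov_\mu(f_n,g)$. We have $\|g\|_2\le1$, and the spectral theorem gives $\cE(g)\le\sup_{x\ge0}xe^{-2tx}\le1/t$. Apply Theorem~\ref{t.main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.clue}]
Let $\Psi(\cU,\omega):=\mu(f_n\,|\,\omega_\cU)\in[0,1]$, and let $g(\omega)$ be its mean over $\cU$. Then
$$
\E\big[\clue(f_n\,|\,\cU)\big]=\frac{\Cov_\mu(f_n,g)}{\Var_\mu(f_n)}\,.
$$
The denominator is bounded away from zero, by the box-crossing bounds for $\phi$ and Lemma~\ref{l.rsw}~(2). For fixed $\omega$, let
$$
d_e(\omega):=\E_\cU[\Psi\,|\,e\in\cU]-\E_\cU[\Psi\,|\,e\notin\cU].
$$
Bessel's inequality for the independent indicators of $\cU$ gives $t(1-t)\sum_ed_e^2\le1$. Moreover, $g=\E_\cU[\Psi\,|\,e\notin\cU]+(1-t)d_e$, and the first summand does not depend on $\omega_e$. Hence
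$$
\cE(g)\le(1-t)^2\sum_e\mu(d_e^2)\le1/t.
$$
Apply Theorem~\ref{t.main} once more.
\end{proof}

\section{Open problems}\label{s.open}

The main question is the range of $q$. Suppose that an edge in the bulk has covariance about $n^{-\iota}$ with $f_n$, and let $g$ be the centred number of open edges in $[-n,n]^2$. This is the test function of Li and Sokal \cite{LS}. Its Dirichlet form is of order $n^2$. If $\iota<1$, the scaling relations of \cite{DM} suggest that its variance is about $n^{4-2\iota}\gg n^2$, and that it has macroscopic correlation with $f_n$. So it should prevent noise sensitivity. The condition $\iota<1$ corresponds to $q>2$; see \cite{DM,Exp} on this exponent.

\begin{quest}[The full range of cluster weights]
Is $f_n$ noise sensitive exactly when $1\le q\le2$? In particular, does Theorem~\ref{t.marks} hold for all $q<2$, and with a logarithmic rate for $q=2$?
\end{quest}

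Our induction needs the marked clusters to be a weak measurement at each scale. This is no longer evident when $1-1/q$ is not small.

\begin{quest}[Sharp sensitivity and exceptional times]
For $q\in(1,q_0]$, does $f_n$ decorrelate as soon as $t$ times the expected number of pivotal edges tends to infinity, as in \cite{GPS}? Does the infinite volume dynamics have exceptional times with an infinite cluster?
\end{quest}

The logarithm in $\eta_{n,L}$ comes from the bound \eqref{e.Z} on the tilt, since Theorem~\ref{t.marks} itself has a polynomial rate. The last question is related to the one in \cite[Section 8]{GP2} on spectral gaps and sparse reconstruction.

\begin{quest}[Rates and the spectral gap]
Can $(\log n)^{-c}$ be replaced by $n^{-c}$ in Theorem~\ref{t.main}? For $q$ close to $1$, is the spectral gap of the critical heat-bath dynamics on the torus bounded away from zero?
\end{quest}

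\begin{thebibliography}{99}

\bibitem{ABGM} D. Ahlberg, E. Broman, S. Griffiths and R. Morris. Noise sensitivity in continuum percolation. \emph{Israel J. Math.} 201 (2014).

\bibitem{AGMT} D. Ahlberg, S. Griffiths, R. Morris and V. Tassion. Quenched Voronoi percolation. \emph{Adv. Math.} 286 (2016).

\bibitem{AM} E. Av\'erous and R. Mahfouf. The near-critical random bond FK-percolation model. arXiv:2509.08938.

\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. Noise sensitivity of Boolean functions and applications to percolation. \emph{Publ. Math. IH\'ES} 90 (1999).

\bibitem{BN} J. van den Berg and P. Nolin. On the four-arm exponent for 2D percolation at criticality. In \emph{In and Out of Equilibrium 3}, Birkh\"auser, 2021.

\bibitem{BGJ} B. Bollob\'as, G. Grimmett and S. Janson. The random-cluster model on the complete graph. \emph{Probab. Theory Related Fields} 104 (1996).

\bibitem{CM} L. Chayes and J. Machta. Graphical representations and cluster algorithms II. \emph{Physica A} 254 (1998).

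\bibitem{DGS} Y. Deng, T. M. Garoni and A. D. Sokal. Critical speeding-up in the local dynamics of the random-cluster model. \emph{Phys. Rev. Lett.} 98 (2007).

\bibitem{DGP} H. Duminil-Copin, C. Garban and G. Pete. The near-critical planar FK-Ising model. \emph{Comm. Math. Phys.} 326 (2014).

\bibitem{DM} H. Duminil-Copin and I. Manolescu. Planar random-cluster model: scaling relations. \emph{Forum Math. Pi} 10 (2022).

\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349 (2017).

\bibitem{GP1} P. Galicza and G. Pete. Sparse reconstruction in spin systems I: iid spins. \emph{Israel J. Math.} 262 (2024).

\bibitem{GP2} P. Galicza and G. Pete. Sparse reconstruction in spin systems II: Ising and other factor of IID measures. arXiv preprint, June 2024.

\bibitem{GPS} C. Garban, G. Pete and O. Schramm. The Fourier spectrum of critical percolation. \emph{Acta Math.} 205 (2010).

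\bibitem{GS} C. Garban and J. E. Steif. \emph{Noise Sensitivity of Boolean Functions and Percolation}. Cambridge University Press, 2014.

\bibitem{Gr} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{Ha} A. B. Harris. Effect of random defects on the critical behaviour of Ising models. \emph{J. Phys. C} 7 (1974).

\bibitem{KST} L. K\"ohler-Schindler and V. Tassion. Crossing probabilities for planar percolation. \emph{Duke Math. J.} 172 (2023).

\bibitem{LS} X.-J. Li and A. D. Sokal. Rigorous lower bound on the dynamic critical exponents of the Swendsen--Wang algorithm. \emph{Phys. Rev. Lett.} 63 (1989).

\bibitem{Exp} \emph{Mixing-rate and thermal exponents for planar random-cluster models}. arXiv:2612.12312.

\bibitem{OAI} OpenAI. Quenched SLE universality for weakly disordered FK--Ising interfaces. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{SSm} O. Schramm and S. Smirnov. On the scaling limits of planar percolation. With an appendix by C. Garban. \emph{Ann. Probab.} 39 (2011).

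\bibitem{SS} O. Schramm and J. E. Steif. Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.} 171 (2010).

\bibitem{TV1} V. Tassion and H. Vanneuville. Noise sensitivity of percolation via differential inequalities. \emph{Proc. London Math. Soc.} 126 (2023).

\bibitem{TV2} V. Tassion and H. Vanneuville. Noise sensitivity of crossings for high temperature Ising model. arXiv:2505.11457.

\end{thebibliography}

\end{document}
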